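\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Weak}{{\rm Weak-}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\allowdisplaybreaks

\begin{document}

\title[Integer points in translated convex bodies]{Sharp $L^{p}$ estimates for the number of integer points in translated convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $L^p(\T^d)$ norm of the lattice point discrepancy of a smooth convex body with positive curvature, dilated by $R$, is $O(R^{d-2-(d-1)/p})$ if $d\geqslant14$ and $p>p_d$, and that this order is attained. For $d\geqslant 29$ one has $p_d=2+6/(d-5)$, while the estimate is false at $p=2+6/(d-4)$. We also improve the known bounds in every dimension $d\geqslant4$.
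\end{abstract}

\maketitle

Let $\Omega\subset\R^d$, $d\geqslant 2$, be a convex body whose boundary is smooth ($C^\infty$) and has positive Gaussian curvature at every point. For a fixed large dilation $R$ we study, as a function of the translation $x\in\T^d$, the discrepancy
\[
\D(R\Omega-x)=\sum_{k\in\Z^d}\chi_{R\Omega-x}(k)-R^d|\Omega|
=\sum_{n\in\Z^d\setminus\{0\}}R^d\widehat{\chi_\Omega}(Rn)\,e(n\cdot x).
\]
Here $e(t)=\exp(2\pi it)$ and the series converges in $L^2(\T^d)$.

The bound $CR^{(d-1)/2}$ for the $L^2$ norm goes back to Kendall \cite{K}, and the bound $CR^{d(d-1)/(d+1)}$ for the $L^\infty$ norm to Hlawka \cite{Hl} and Herz \cite{H}. In the pointwise problem M\"uller \cite{M} and Guo \cite{Gu} lowered the exponent to about $d-2+1/d$ for large $d$. For ellipsoids the exponent $d-2$ was reached by Bentkus and G\"otze \cite{BG} when $d\geqslant9$, and by G\"otze \cite{G} when $d\geqslant5$. Huxley \cite{Hu} found that in the plane Kendall's bound holds in $L^4$ with a logarithmic loss. Brandolini, Colzani, Gigante and Travaglini \cite[Corollary 3]{BCGT} then proved, using only convexity and the decay of $\widehat{\chi_\Omega}$, that
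\begin{equation}\label{old}
\|\D(R\Omega-x)\|_{L^p(\T^d)}\leqslant C
\begin{cases}
R^{(d-1)/2}&\text{if }p<2d/(d-1),\\
R^{(d-1)/2}\log^{1/p}(R)&\text{if }p=2d/(d-1),\\
R^{\frac{d(d-1)}{d+1}\left(1-\frac1p\right)}&\text{if }p>2d/(d-1).
\end{cases}
\end{equation}
These are also the estimates reported in the recent survey \cite[\S5]{Sc}. Larger exponents are reached in \cite{CGG}, but with an additional average in $R$.

The first line of \eqref{old} is sharp. Our aim is to find the sharp form of the third. For $d\geqslant14$ put
\[
p_d=2+\max\left\{\frac6{d-5},\ \frac4{d-13},\ \frac8{d-13}-\frac{d-13}{d-9}\right\}.
\]
Thus $p_{14}=49/5$, $p_{17}=7/2$, and $p_d=2+6/(d-5)$ for $d\geqslant29$. We prove in Theorem \ref{main} that
\begin{equation}\label{new}
\|\D(R\Omega-x)\|_{L^p(\T^d)}\leqslant CR^{\,d-2-(d-1)/p}
\qquad\text{if }d\geqslant14\text{ and }p_d<p\leqslant+\infty.
\end{equation}
Theorem \ref{sharp} shows that this order of growth is attained, and that \eqref{new} is false when $2\leqslant p\leqslant2+6/(d-4)$. So for $d\geqslant 29$ the range of $p$ is also optimal, up to an interval of length $6/((d-4)(d-5))$. The case $p=+\infty$ is obtained along the way, but the finite exponents do not follow from it: interpolation between \eqref{old} and the bound $R^{d-2}$ gives only the exponent $d-2-d(d-3)/((d-1)p)$. Theorem \ref{main} also contains a weak type estimate which improves the third line of \eqref{old} for every $d\geqslant4$ and every finite $p$.

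We do not decide whether \eqref{new} holds for $2+6/(d-4)<p\leqslant p_d$. Nor do we find the true order of growth for $2d/(d-1)<p\leqslant p_d$, or for $d\leqslant13$.

In the proof the frequencies are cut into cubes. A gap principle, modelled on the multiplicative inequality of \cite{BG}, shows that along a ray only a few cubes carry a large exponential sum. The other cubes are estimated in $L^\infty$. On the exceptional ones we difference the phase, as is done in \cite{M,Gu}, but inside a Tomas type argument for level sets, as in Bourgain \cite{B}.

From now on $m=d-1$. We write $u=(u',u_d)$ and identify $\R^m$ with $\{u_d=0\}$. The notation $A\lesssim B$ means $A\leqslant CB$, and
\[
\|f\|_{\Weak L^p}^p=\sup_{t>0}t^p\,|\{|f|>t\}|.
\]
A symmetric form is \emph{definite of size $\lambda$} if its eigenvalues have the same sign and moduli comparable to $\lambda$. A \emph{bump at scale $L$} is a function supported in a set of diameter $O(L)$ whose derivatives of order $i\geqslant0$ are $O(L^{-i})$. We fix a smooth $\gamma\geqslant0$ supported in $(-1,1)^d$ with $\sum_{k\in\Z^d}\gamma(y-k)=1$, and we call the functions $\gamma(u/L-k)$ the \emph{partition at scale $L$}.

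We begin with a standard form of van der Corput's second derivative test.

\begin{lemma}\label{vdc}
Let $w$ be a bump at scale $L\geqslant1$ on $\R^m$. Let $\phi$ be a real function on a convex neighborhood of its support, with Hessian definite of size $\lambda$, and with derivatives of order $i\geqslant2$ bounded by $C_i\lambda L^{2-i}$. Then
\[
\Big|\sum_{u\in\Z^m}w(u)e(\phi(u))\Big|\lesssim L^m\Big(\lambda+\frac1{\lambda L^2}\Big)^{m/2}.
\]
\end{lemma}

\begin{proof}
By Poisson summation the sum equals $\sum_kI_k$, where $I_k=\int w(u)e(\phi(u)-k\cdot u)\,du$. The gradient in $u$ of $\phi(u+v)-\phi(u)$ has modulus at least $c\lambda|v|$. Hence $d$ integrations by parts give
\[
|I_k|^2\lesssim\int_{\R^m}L^m(1+\lambda L|v|)^{-d}\,dv\lesssim\lambda^{-m}.
\]
Fix $u_0$ in the support of $w$, and use this bound when $|k-\nabla\phi(u_0)|\leqslant C(1+\lambda L)$. For the other $k$, integration by parts gives $|I_k|\lesssim L^m(L|k-\nabla\phi(u_0)|)^{-d}$, and these terms add up to $O(1)$.
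\end{proof}

Both the low and the high frequencies of the discrepancy lead to sums of the following kind. Let $U\subset\R^d$ be bounded, open and convex. Let $\psi(y)$, $\theta(y,x')$ and $b(y,x')$ be defined for $y\in U$ and $x'\in[-1,2]^m$, with bounded derivatives of every order. Suppose that $\psi$ and $\theta$ are real, that $b$ vanishes for $y$ outside a fixed compact subset of $U$, and that, uniformly in $y\in U$:
\begin{itemize}
\item[(A)] the restriction of $\partial_d\psi''(y)$ to $\R^m$ is definite of size $1$;
\item[(B)] there is a unit vector $\omega=\omega(y)$ such that $\psi'''(y)(\omega,\omega,\cdot)=0$ and $\psi'''(y)(\omega,\cdot,\cdot)$ is definite of size $1$ on $\omega^\perp$;
\item[(C)] $|\nabla_{x'}\theta(y,x')-\nabla_{x'}\theta(\tilde y,x')|\gtrsim|y-\tilde y|$ whenever $y_d=\tilde y_d$.
\end{itemize}
Given a large $X$, a real $M\geqslant1$ and an integer $q$ with $1\leqslant q\leqslant M$, put
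\[
\Phi(u)=MX^2\psi(u/X),\qquad K=(X/M)^{1/2}.
\]
For $u\in\Z^m\times q^{-1}\Z$ and $x\in[0,1]^d$ define
\[
E_u(x)=b(u/X,x')\,e\big(\Phi(u)+X\theta(u/X,x')+qu_dx_d\big).
\]
We call $S=\sum_uE_u$ a \emph{model sum}, and we write $S_W=\sum_uW(u)E_u$. Constants will not depend on $X$, $M$, $q$. Since $\Phi'''(u)=K^{-2}\psi'''(u/X)$, condition (A) has the following consequence.
\begin{itemize}
\item[(D)] If $v\neq0$ and $|v_d|\geqslant C|v'|$, the phase $u'\mapsto\Phi(u+v)-\Phi(u)$ satisfies the assumptions of Lemma \ref{vdc} on the convex set where $u,u+v\in XU$, with $\lambda=|v_d|/K^2$ and any $L\leqslant X$.
\end{itemize}

\begin{lemma}\label{tt}
Let $0<\tau\leqslant1$ and $f\in L^2([0,1]^d)$.

\textbf{(1)} Assume that $1\leqslant\rho\leqslant q$, $1\leqslant L\leqslant X$, $\tau K^2\leqslant L$ and $\rho K^2\leqslant\tau L^2$. If $W$ is a sum of $J$ distinct functions of the partition at scale $L$, then
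\[
\Big|\int S_W\bar f\Big|\lesssim\Big(\frac{qJL^d}{\rho\tau K^2}\Big)^{1/2}\|f\|_2+qX^d\tau^{m/4}\|f\|_1.
\]

\textbf{(2)} Without further assumptions,
\[
\Big|\int S\bar f\Big|\lesssim\Big(\frac{MX^m}{\tau}\Big)^{1/2}\|f\|_2+qX^d\tau^{m/4}\|f\|_1.
\]
\end{lemma}

\begin{proof}
Functions $E_u$ with different $u_d$ are orthogonal in $x_d$. If $u_d=\tilde u_d$, then by (C) and integration by parts the integral of $E_u\overline{E_{\tilde u}}$ against a smooth cutoff in $x'$ is $O((1+|u-\tilde u|)^{-d})$. Put $c(u)=\int E_u\bar f$. Schur's test and duality give
\begin{equation}\label{bessel}
\sum_u|c(u)|^2\lesssim\|f\|_2^2.
\end{equation}

(1) Let $s_0=q^{-1}\lceil C_0q/\rho\rceil$, with $C_0$ a large constant, and let $\Sigma$ be the set of the vectors $(0,s)$ with $s\in s_0\Z\cap[0,\tau K^2]$. Then $\#\Sigma\gtrsim\rho\tau K^2$. If $w$ is one of the $J$ functions, the Cauchy--Schwarz inequality gives
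\[
\Big|\sum_u(wc)(u)\Big|^2\lesssim\frac{qL^d}{(\#\Sigma)^2}\sum_{v_1,v_2\in\Sigma}\sum_u(wc)(u+v_1)\overline{(wc)(u+v_2)}.
\]
If $v=v_1-v_2\neq0$, the inner sum is at most
\[
\|f\|_1^2\,\sup_{x,\tilde x}\Big|\sum_uw(u+v)w(u)E_{u+v}(x)\overline{E_u(\tilde x)}\Big|.
\]
Here $\lambda=|v_d|/K^2\geqslant C_0/(\rho K^2)\geqslant C_0/X$. The terms of the phase containing $\theta$ have derivatives of order $i$ bounded by $CX^{1-i}$, so they do not affect (D). Moreover $\lambda\leqslant\tau$ and $1/(\lambda L^2)\leqslant\tau$. Applying Lemma \ref{vdc} for each of the $O(qL)$ values of $u_d$, we bound the supremum by $CqL^d\tau^{m/2}$. Therefore
\[
\Big|\sum_u(wc)(u)\Big|\lesssim\Big(\frac{qL^d}{\rho\tau K^2}\sum_u|(wc)(u)|^2\Big)^{1/2}+qL^d\tau^{m/4}\|f\|_1.
\]
Only $O((X/L)^d)$ functions $w$ meet $XU$. Summing over them, and using Cauchy--Schwarz and \eqref{bessel}, we obtain (1).

(2) If $qK^2\leqslant\tau X^2$, apply (1) with $L=X$, $\rho=q$ and $J=O(1)$. Otherwise $q\tau K^2<q^2/M^2\leqslant1$, that is $qX^d\leqslant MX^m/\tau$, and \eqref{bessel} is enough.
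\end{proof}

In the next two lemmas $d\geqslant14$ and $M\leqslant X$, so that $1\leqslant K\leqslant X^{1/2}$. Let $\mathcal Z$ be the set of the $z\in K\Z^d$ whose cube $z+[-K,K]^d$ lies in $XU$. For $z\in\mathcal Z$ define
\[
\eta(z)=K^{-m}\sup\Big|\sum_{u\in a+\Z^d}w\Big(\frac{u-z}K\Big)e(\Phi(u)+\xi\cdot u)\Big|,
\]
where the supremum is over $a,\xi\in\R^d$ and over all $w$ supported in $[-1,1]^d$ with $\|w\|_{C^{2d}}\leqslant1$. The trivial bound is $\eta(z)\lesssim K$. We show that the cubic part of $\Phi$ always saves this factor $K$, and that the quadratic part gives a further saving unless it has many approximate periods.

\begin{lemma}\label{cubic}
For $1\leqslant H\leqslant K^{1/2}$ let
\[
G(z)=\Big\{g\in\Z^m:\ |g|\leqslant H,\ \operatorname{dist}(\Phi''(z)g,\Z^d)\leqslant\frac1{12H}\Big\}.
\]
Then
\[
\eta(z)^2\lesssim H^{3-m}\,\#G(z)+H^{2-m/2}.
\]
In particular, the choice $H=1$ gives $\eta(z)\lesssim1$.
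\end{lemma}

\begin{proof}
Put $Q=\Phi''(z)$ and $T=\psi'''(z/X)$, and let $T_g$ be the symmetric matrix $T(g,\cdot,\cdot)$. Since $MX^{2-i}\leqslant K^{-i}$ for $i\geqslant4$, the remainder in the third order Taylor expansion of $\Phi$ at $z$ can be absorbed in $w$. Divide the new $w(y)$ by $\exp(-\pi|y|^2)$. The quotient has a Fourier transform with bounded $L^1$ norm, so it suffices to estimate, uniformly in $a$ and $\xi$,
\[
\Theta=\sum_{v\in a+\Z^d}\exp(-\pi|v|^2/K^2)\,e\Big(\xi\cdot v+\frac{Q(v,v)}2+\frac{T(v,v,v)}{6K^2}\Big).
\]
In $|\Theta|^2$ write the two variables as $v\pm g/2$, with $g\in\Z^d$. This gives
\[
|\Theta|^2\leqslant\sum_g\exp\Big(\frac{-\pi|g|^2}{2K^2}\Big)\Big|\sum_{v\in a+g/2+\Z^d}\exp\Big(\frac{-2\pi|v|^2}{K^2}\Big)e\Big(Qg\cdot v+\frac{T_gv\cdot v}{2K^2}\Big)\Big|.
\]
By Poisson summation and the formula for the Fourier transform of a Gaussian, the inner sum has modulus at most $K^dA(g)$, where
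\[
A(g)=\det(4+T_g^2)^{-1/4}\sum_{k\in\Z^d}\exp\Big(-2\pi K^2\big|(4+T_g^2)^{-1/2}(Qg-k)\big|^2\Big).
\]
Since $d+m-1=2m$, it is enough to prove that for $\Lambda\geqslant1$
\begin{equation}\label{goal}
\sum_{|g|\leqslant\Lambda K}A(g)\lesssim K^{m-1}\big(H^{3-m}\,\#G(z)+H^{2-m/2}\big).
\end{equation}
Here and in the rest of this proof the constants may grow like a power of $\Lambda$.

Let $\sigma_1\geqslant\dots\geqslant\sigma_d\geqslant2$ be the eigenvalues of $(4+T_g^2)^{1/2}$, that is, the singular values of $2+iT_g$. They are $O(K)$, hence $A(g)\lesssim(\sigma_1\cdots\sigma_d)^{-1/2}$. Let $\omega$ be as in (B), and let $g^\perp$ be the projection of $g$ on $\omega^\perp$. The vector $T_g\omega=T_\omega g^\perp$ is orthogonal to $\omega$ and has length comparable to $|g^\perp|$. The compression of $2+iT_g$ to a plane containing $\omega$ and $T_g\omega$ has a determinant with real part $4+|T_g\omega|^2$. Therefore
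\begin{equation}\label{two}
\sigma_1\sigma_2\gtrsim(1+|g^\perp|)^2.
\end{equation}

Let $\mu(g)$ be the smallest modulus of an eigenvalue of the compression of $T_g$ to $\omega^\perp$. By the min-max principle, $\sigma_m\geqslant\mu(g)$. The $m$ eigenvalues of this compression are Lipschitz functions of $g\in\R^d$. By (B) they are monotone, with slope comparable to $1$, along each line parallel to $\omega$. On such a line the set $\{\mu\leqslant t\}$ is thus covered by $m$ intervals of length $O(t)$. It follows that for $r,t\geqslant1$ there are $O(r^mt)$ integer points with $|g^\perp|\leqslant r$ and $\mu(g)\leqslant t$. A dyadic summation gives
\[
\sum_{\substack{|g|\leqslant\Lambda K\\ \mu(g)>H}}A(g)\lesssim\sum_{\substack{|g|\leqslant\Lambda K\\ \mu(g)>H}}\frac{\mu(g)^{-(m-2)/2}}{1+|g^\perp|}\lesssim K^{m-1}H^{2-m/2}.
\]

For the remaining $g$, tile $\R^d$ by cubes of side $H$ arranged in tubes parallel to $\omega$. In each tube only $O(1)$ cubes meet $\{\mu\leqslant H\}$. Let $I$ be the set of the integer points with $|g|\leqslant\Lambda K$ in one such cube. Let $g_0\in I$ minimize $\det(4+T_g^2)$, and let the $\sigma_i$ now refer to $g_0$. For $g\in I$ we have $4+T_g^2\leqslant C(4+T_{g_0}^2+H^2)$ as quadratic forms. Hence, in coordinates which diagonalize $T_{g_0}$,
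\[
A(g)\leqslant\prod_{i=1}^d\sigma_i^{-1/2}\sum_{k\in\Z^d}\exp\Big(-c\sum_{i=1}^d\frac{K^2(Qg-k)_i^2}{(\sigma_i+H)^2}\Big).
\]
Divide $\R^d$ into small cubes of diameter $1/(12H)$. At most $CH\,\#G(z)$ pairs $(g,k)\in I\times\Z^d$ have $Qg-k$ in a given small cube. Indeed $g$ determines $k$, the set $I$ splits into $O(H)$ classes of diameter at most $H$ with constant $g_d$, and the difference of two admissible $g$ in one class belongs to $G(z)$. Summing over the small cubes and using $H^2\leqslant K$, we get
\[
\sum_{g\in I}A(g)\lesssim H\,\#G(z)\prod_{i=1}^d\frac{1+H\sigma_i/K}{\sigma_i^{1/2}}\lesssim\frac{H^3\,\#G(z)}{1+|g_0^\perp|}.
\]
In the last step we used $H\sigma_i/K\lesssim\sigma_i^{1/2}$ for $i\geqslant3$, and $H\sigma_i/K\lesssim H$ together with \eqref{two} for $i=1,2$. The sum of $(1+|g_0^\perp|)^{-1}$ over the tubes is $O(1+K^{m-1}H^{-m})=O(K^{m-1}H^{-m})$. This proves \eqref{goal}.
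\end{proof}

Next comes the gap principle. For quadratic phases the idea is due to Bentkus and G\"otze \cite{BG}.

\begin{lemma}\label{gap}
There is a constant $C_1$ such that if $z,\tilde z\in\mathcal Z$, $\tau\leqslant1$ and
\[
|z_d-\tilde z_d|=\tau K^2\geqslant C_1(K+|z'-\tilde z'|),
\]
then $\min\{\eta(z),\eta(\tilde z)\}\lesssim\tau^{(d-9)/4}$.
\end{lemma}

\begin{proof}
Suppose first that $\tau\leqslant K^{-1/2}$. Multiply a sum in the definition of $\eta(z)$ by the conjugate of one for $\eta(\tilde z)$, and call the variables $u+v$ and $u$. There are $O(K^{d+1})$ pairs $(v,u_d)$, and $v=z-\tilde z+O(K)$. Since $\tau\geqslant1/K$, by (D) and Lemma \ref{vdc} each sum over $u'$ is $O(K^m\tau^{m/2})$. Hence
\[
\eta(z)\eta(\tilde z)\lesssim K^2\tau^{m/2}\leqslant\tau^{(d-9)/2}.
\]

Suppose now that $\tau>K^{-1/2}$, and take $H=1/\tau$ in Lemma \ref{cubic}. By (D), the restriction $B$ of $\Phi''(z)-\Phi''(\tilde z)$ to $\R^m$ is definite of size $1/H$. If $g\in G(z)$ and $\tilde g\in G(\tilde z)$, then
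\[
g\cdot B\tilde g=\Phi''(z)g\cdot\tilde g-\Phi''(\tilde z)\tilde g\cdot g
\]
is within $1/6$ of an integer. So the polynomial $P(\xi)=\sum_{g\in G(z)}e(g\cdot\xi)$ satisfies $|P(B\tilde g)|\geqslant\#G(z)/2$. The points $B\tilde g$ are bounded and $c/H$ separated in $\R^m$, hence a ball of radius $1/H$ in $\T^m$ contains $O(1)$ of them. For such points, and for polynomials of degree at most $H$, the large sieve inequality states that
\[
\sum_{\tilde g\in G(\tilde z)}|P(B\tilde g)|^2\lesssim H^m\|P\|_{L^2(\T^m)}^2.
\]
Thus $\#G(z)\,\#G(\tilde z)\lesssim H^m$. One of the two sets has $O(H^{m/2})$ elements, and at the corresponding point Lemma \ref{cubic} gives $\eta^2\lesssim H^{3-m/2}\leqslant\tau^{(d-9)/2}$.
\end{proof}

We can now estimate the model sums.

\begin{theorem}\label{model}
Let $S$ be a model sum.

\textbf{(1)} If $d\geqslant2$ and $r=2+4/m$, then
\[
\|S\|_{\Weak L^r}^r\lesssim MX^m(qX^d)^{4/m}.
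\]

\textbf{(2)} Let $d\geqslant14$ and $M\leqslant X$, and put
\[
V=qMX^m,\qquad\alpha=\frac4{d-13},\qquad\beta=\frac{d-13}{d-9}.
\]
If $2+\alpha<p\leqslant+\infty$, then $\|S\|_{L^p}\lesssim V^{1-1/p}q^{-\beta/p}$.
\end{theorem}

\begin{proof}
If $|\int S\bar f|\leqslant A\|f\|_2+B\|f\|_1$ for all $f$, then
\begin{equation}\label{level}
|\{|S|>2B\}|\leqslant A^2/B^2,
\end{equation}
as one sees by taking $f=S/|S|$ on this set and $f=0$ elsewhere. Point (1) follows from \eqref{level}, Lemma \ref{tt}(2) with $\tau$ ranging over $(0,1]$, and the trivial bound $|S|\lesssim qX^d$.

We turn to (2). Observe that $(d-9)/4=1+1/\alpha$. For $Y\geqslant1$ call $z\in\mathcal Z$ \emph{$Y$-bad} if $\eta(z)>C_2Y^{-1-1/\alpha}$, with $C_2$ a large constant. By Lemma \ref{cubic} no point is $1$-bad. Let $L\geqslant K$, and consider a column $\{|z'-z_0'|\lesssim L\}$. Cut the range of $z_d$ into $O(MY)$ intervals of length $K^2/Y$. By Lemma \ref{gap}, two $Y$-bad points of the column with last coordinates in the same interval are at distance $O(L)$. Hence
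\begin{equation}\label{count}
\text{the $Y$-bad points of the column lie in $O(MY)$ balls of radius $L$.}
\end{equation}
With $L=K$ we see that a line parallel to the last axis contains $O(MY)$ points which are $Y$-bad. The sum of $\eta(z)$ over the other points of $\mathcal Z$ on the line is therefore at most
\[
C\sum_{i\geqslant0}M\,2^iY\,(2^iY)^{-1-1/\alpha}\lesssim MY^{-1/\alpha}.
\]

Suppose that $W$ has derivatives of order $i\geqslant0$ bounded by $CK^{-i}$, and vanishes on the cubes of all the $Y$-bad points. Split $S_W$ by the partition at scale $K$, and split $\Z^m\times q^{-1}\Z$ into $q$ cosets of $\Z^d$. Since $K^2\leqslant X$, on each cube $X\theta(u/X,x')$ is an affine function of $u$ plus a term which can be absorbed in the bump. So each piece is $O(K^m\eta(z))$. There are $O((X/K)^m)$ lines, whence
\begin{equation}\label{good}
\|S_W\|_\infty\lesssim VY^{-1/\alpha}.
\end{equation}
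With $Y=1$ and $W=1$ this gives $\|S\|_\infty\lesssim V$.

We claim that for every $Y\geqslant1$
\begin{equation}\label{claim}
\Big|\int S\bar f\Big|\lesssim(VYq^{-\beta})^{1/2}\|f\|_2+VY^{-1/\alpha}\|f\|_1.
\end{equation}
Define $\tau\leqslant1$ by $qX^d\tau^{m/4}=VY^{-1/\alpha}$, that is, $\tau^m=K^{-8}Y^{12-m}$. With $Z=(K^2/Y^3)^{1/m}$ we have
\[
1/\tau=YZ^4,\qquad\tau^3K^2=Z^{d-13}.
\]
If $Z^{d-9}<q$, then $MX^m/\tau=VYZ^4/q\leqslant VYq^{-\beta}$, and \eqref{claim} follows from Lemma \ref{tt}(2).

If $Z^{d-9}\geqslant q$, put $\rho=q^\beta$ and $L=\tau K^2$. Then $\tau L^2=Z^{d-13}K^2\geqslant\rho K^2$, and in particular $K\leqslant L\leqslant X$. Let $W$ be the sum of those functions of the partition at scale $L$ whose support meets the cube of a $Y$-bad point. By \eqref{count} their number is $J\lesssim(X/L)^mMY$, so that
\[
\frac{qJL^d}{\rho\tau K^2}\lesssim VYq^{-\beta}.
\]
Now \eqref{claim} follows from Lemma \ref{tt}(1) for $S_W$ and from \eqref{good} for $S_{1-W}$.

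By \eqref{level} and \eqref{claim}, $|\{|S|>t\}|\lesssim q^{-\beta}V^{1+\alpha}t^{-2-\alpha}$ for $0<t\lesssim V$. We conclude by integrating against $pt^{p-1}dt$.
\end{proof}

We return to the discrepancy and prove our main result.

\begin{theorem}\label{main}
Let $\Omega\subset\R^d$ be a convex body with smooth boundary and positive Gaussian curvature, and let $R>2$.

\textbf{(1)} If $d\geqslant2$ and $p=2(d+2)/(d-1)$, then
\[
\|\D(R\Omega-x)\|_{\Weak L^p(\T^d)}\leqslant CR^{(d+3)/p}.
\]

\textbf{(2)} If $d\geqslant14$ and $p_d<p\leqslant+\infty$, then
\[
\|\D(R\Omega-x)\|_{L^p(\T^d)}\leqslant CR^{\,d-2-(d-1)/p}.
\]
The constants depend only on $\Omega$ and $p$.
\end{theorem}

\begin{proof}
We may assume that $R$ is large and that the origin is interior to $\Omega$. The support function $h(\xi)=\sup_{y\in\Omega}\xi\cdot y$ is smooth for $\xi\neq0$ and homogeneous of degree one, and $h''(\xi)$ is positive semidefinite with kernel $\R\xi$. By the divergence theorem and stationary phase (see \cite[\S7.7]{Ho} or \cite[\S1.2]{So}), for $|\xi|\geqslant1$
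\[
\widehat{\chi_\Omega}(\xi)=a_+(\xi)e(-h(\xi))+a_-(\xi)e(h(-\xi)),
\]
where the derivatives of order $i\geqslant0$ of $a_\pm$ are $O(|\xi|^{-(d+1)/2-i})$. Decompose the frequencies smoothly according to $|n|\approx N$, with $N=2^iR\gtrsim1$ and $i\in\Z$. Up to conjugation and a change of sign of $x$, each dyadic piece of the discrepancy is a sum of $O(1)$ functions
\[
\D_N=R^{m/2}N^{-m/2-1}S_N,\qquad S_N(x)=\sum_{n\in\Z^d}a(n/N)\,e(Rh(n)+n\cdot x).
\]
Here $a$ has uniformly bounded derivatives, and it is supported in a small ball, taken from a fixed finite family, around a point $\xi_0\neq0$. After permuting and reflecting the coordinates, the last coordinate is positive on this ball. Clearly
\begin{equation}\label{triv}
\|\D_N\|_\infty\lesssim(RN)^{m/2},\qquad\|\D_N\|_2^2\lesssim R^m/N.
\end{equation}

Suppose that $N\leqslant R$ and that $N$ is large. By homogeneity $h'''(\xi)(\xi,\cdot,\cdot)=-h''(\xi)$. So, if the ball is small enough, there is $v\in\Z^d$, with direction close to that of $\xi_0$, such that $h'''(\xi)(v,\cdot,\cdot)$ is negative definite on $\R^m$ for $\xi$ in a slightly larger ball. Put $\mathcal Lu=(u',0)+u_dv$, and split $\Z^d$ into the $v_d$ cosets $n_0+\mathcal L\Z^d$. Each coset contributes $e(n_0\cdot x)S(\mathcal L^{t}x)$, where $S$ is the model sum with
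\[
X=N,\quad M=R/N,\quad q=1,\quad\psi(y)=h(\mathcal Ly+n_0/N),\quad\theta(y,x')=y'\cdot x'.
\]
Condition (A) holds by the choice of $v$, (B) holds with $\mathcal L\omega$ parallel to $\mathcal Ly+n_0/N$, and (C) is obvious. The map $x\mapsto\mathcal L^tx$ preserves the measure of $\T^d$.

Suppose next that $N=qR$ with $q=2^i>1$. Write $n=(n',j)$ and apply Poisson summation in $n'$:
\[
S_N(x)=\sum_j\sum_{k\in\Z^m}e(jx_d)\,j^m\int_{\R^m}a\Big(\frac{j\zeta}N,\frac jN\Big)e\Big(jR\Big(h(\zeta,1)+\zeta\cdot\frac{k+x'}R\Big)\Big)d\zeta.
\]
The Hessian of $h(\zeta,1)$ is positive definite, and $-\nabla_\zeta h(\zeta,1)$ maps $\R^m$ diffeomorphically onto the interior of the projection of $-\Omega$. On this convex set $F(y')=\min_\zeta\{h(\zeta,1)+\zeta\cdot y'\}$ is smooth, with negative definite Hessian. We use stationary phase with parameters \cite[Theorem 7.7.6]{Ho}, taken to a high order, and integration by parts where there is no critical point. This gives
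\[
S_N(x)=q^{m/2}\sum_{j,k}\tilde a\Big(\frac{k+x'}R,\frac jN\Big)e\Big(jRF\Big(\frac{k+x'}R\Big)+jx_d\Big)+O(1),
\]
where $\tilde a$ has uniformly bounded derivatives, and is supported in a fixed compact set on which $F(y')$ is defined and $y_d>0$. Divide $[0,1]^m$ into cubes of side $1/q$. On the cube with corner $x_0$ replace $x'$ by $x_0+x'/q$, and put $u=(k,j/q)$. The double sum becomes the model sum with $X=R$, $M=q$ and
\[
\psi(y)=y_dF\Big(y'+\frac{x_0}R\Big),\qquad
\theta(y,x')=y_d\int_0^1x'\cdot\nabla F\Big(y'+\frac{x_0}R+\frac{tx'}{qR}\Big)dt.
\]
Conditions (A), (B) and (C) follow from the definiteness of $F''$, with $\omega=(0,\dots,0,1)$. The distribution function of the double sum on $\T^d$ is the average of those of these $q^m$ model sums.

(1) In both cases Theorem \ref{model}(1) gives, with $r=2+4/m$,
\[
\|\D_N\|_{\Weak L^r}^r\lesssim R^{d+2}/N.
\]
For bounded $N$ this follows from \eqref{triv}. Given $t>0$, let $N_0=ct^{2/m}/R$ with $c$ small. By \eqref{triv} the pieces with $N\leqslant N_0$ add up to at most $t/2$. Since $\Weak L^r$ is normable, the other pieces can be summed as a geometric series. Hence
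\[
|\{x\in\T^d:|\D(R\Omega-x)|>t\}|\lesssim t^{-r}R^{d+2}/N_0\lesssim t^{-2-6/m}R^{d+3}.
\]

(2) For $2+\alpha<s\leqslant+\infty$, Theorem \ref{model}(2) gives
\begin{equation}\label{pieces}
\|\D_N\|_s\lesssim R^{d-2-m/s}
\begin{cases}
(N/R)^{(d-5)/2-(d-2)/s}&\text{if }N\leqslant R,\\
(N/R)^{1-(2+\beta)/s}&\text{if }R<N\leqslant R^2.
\end{cases}
\end{equation}
The condition $M\leqslant X$ fails when $N<R^{1/2}$. In that case $N^d\leqslant MN^m$, and the same bound follows from the Hausdorff--Young inequality $\|S_N\|_s\lesssim N^{d(1-1/s)}$. The first exponent in \eqref{pieces} is positive exactly when $s>2+6/(d-5)$.

Let $\varphi\geqslant0$ be smooth, with integral $1$ and support in $\Omega\cap(-\Omega)$, and let $\varphi_\delta(y)=\delta^{-d}\varphi(y/\delta)$ for $0<\delta<1$. By convexity
\[
\chi_{(R-\delta)\Omega}*\varphi_\delta\leqslant\chi_{R\Omega}\leqslant\chi_{(R+\delta)\Omega}*\varphi_\delta,
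\]
and therefore
\begin{equation}\label{smooth}
|\D(R\Omega-x)|\leqslant\max_\pm\big|\big(\D((R\pm\delta)\Omega-\cdot)*\varphi_\delta\big)(x)\big|+CR^m\delta.
\end{equation}
We decompose the right hand side as above, with $R\pm\delta$ in place of $R$. The factor $\widehat\varphi(\delta n)$ can be included in $a$. It multiplies \eqref{triv} and \eqref{pieces} by $C_A(1+\delta N)^{-A}$, for any $A$. Take $\delta=1/R$, and use \eqref{pieces} with $s=+\infty$ for $N\leqslant R^2$ and \eqref{triv} for $N>R^2$. This gives $|\D(R\Omega-x)|\lesssim R^{d-2}$.

Let $p_d<p<+\infty$. We can choose $s\neq2+\beta$ such that
\[
s>2+\max\{\alpha,\,6/(d-5)\},\qquad s^*=\max\{s,\,2s-2-\beta\}<p.
\]
This follows from the definition of $p_d$, since $6/(d-5)>\alpha$ only when $d>29$, and then $6/(d-5)<\beta$. For $0<\ell\lesssim1$ take $\delta=c\ell/R$, so that the last term in \eqref{smooth} is at most $\ell R^{d-2}/2$. By \eqref{pieces}, the sum of the smoothed pieces with $N\leqslant R^2$ has $L^s$ norm at most $CR^{d-2-m/s}\ell^{1-s^*/s}$. By \eqref{triv}, the sum of the others has $L^2$ norm at most $CR^{d-2-m/2}$. Chebyshev's inequality gives
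\[
|\{x\in\T^d:|\D(R\Omega-x)|>\ell R^{d-2}\}|\lesssim R^{-m}(\ell^{-s^*}+\ell^{-2}).
\]
Since $p>s^*>2$, we conclude by integrating against $R^{(d-2)p}p\ell^{p-1}d\ell$ over $0<\ell\lesssim1$.
\end{proof}

At $p=2(d+2)/(d-1)$ the exponent in \eqref{old} is $(d+4-4/(d+1))/p$. Hence point (1) has a smaller exponent as soon as $d\geqslant4$. By interpolation with the cases $p=2d/(d-1)$ and $p=+\infty$ of \eqref{old}, the gain extends to all the intermediate $p$.

To see that point (2) is sharp we use a body with two parabolic caps. The pointwise discrepancy of paraboloids has been studied by Chamizo and Pastor \cite{CP}. If $\Omega=-\Omega$, the classical asymptotic formula for the Fourier transform (see \cite[Theorem 4]{BCGT}) reads
\begin{equation}\label{asy}
\widehat{\chi_\Omega}(\xi)=\frac{\sin\big(2\pi h(\xi)-\pi(d-1)/4\big)}{\pi\,\kappa(\xi)^{1/2}\,|\xi|^{(d+1)/2}}+O\big(|\xi|^{-(d+3)/2}\big),
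\end{equation}
where $\kappa(\xi)$ is the Gaussian curvature at the boundary point with outer normal $\xi/|\xi|$.

\begin{theorem}\label{sharp}
For every $d\geqslant5$ there is a convex body $\Omega\subset\R^d$ with smooth boundary and positive Gaussian curvature for which
\[
\limsup_{R\to+\infty}\left\{R^{-(d-2)+(d-1)/p}\,\|\D(R\Omega-x)\|_{L^p(\T^d)}\right\}
\]
\textbf{(1)} is positive if $2\leqslant p\leqslant+\infty$;\newline
\textbf{(2)} is infinite if $2\leqslant p\leqslant2+6/(d-4)$.
\end{theorem}

\begin{proof}
By mollifying $|t|$ we get a smooth, even, convex function $g$ with $g''(0)>0$ and $g(t)=|t|$ for $|t|\geqslant1/128$. Let
\[
\Omega=\{y\in\R^d:\ |y'|^2+g(y_d)\leqslant1/64\}.
\]
The Hessian of the defining function can degenerate only in the direction of the last axis. This direction is tangent to $\partial\Omega$ only where $y_d=0$, and there $g''>0$. Hence the curvature is positive. For $|\xi'|\leqslant\xi_d/8$ we have
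\[
h(\xi)=\frac{\xi_d}{64}+\frac{|\xi'|^2}{4\xi_d}.
\]

Fix $Y\geqslant1$, and let $\nu$ run over the positive integers $\nu\leqslant Y$ with $\nu\equiv1\pmod{16}$. Let $\Lambda\equiv1\pmod{16}$ be a large common multiple of them, and put $R=4\Lambda$ and $j_\nu=\Lambda/\nu$. Then $j_\nu\equiv1\pmod{16}$, and for $|n'|\leqslant j_\nu/8$
\[
Rh(n',j_\nu)=\frac{\Lambda j_\nu}{16}+\nu|n'|^2\equiv\frac1{16}\pmod1.
\]
Since $\sin(\pi/8-\pi(d-1)/4)\neq0$, by \eqref{asy} the Fourier coefficients of the discrepancy at all these frequencies are real, have the same sign, and have modulus comparable to $R^{m/2}j_\nu^{-m/2-1}$.

Let $w\geqslant0$ be smooth and supported in $\{|\zeta|\leqslant1/8\}\subset\R^m$, with $w(0)=1$. Put
\[
P_j(x')=\sum_{n'\in\Z^m}w(n'/j)e(n'\cdot x'),\qquad
f(x)=\sum_\nu\nu^{-1/2}j_\nu^{-m/p}P_{j_\nu}(x')e(j_\nu x_d).
\]
By Parseval's identity,
\[
\Big|\int_{\T^d}\D(R\Omega-x)\overline{f(x)}\,dx\Big|\gtrsim R^{d-2-m/p}\sum_\nu\nu^{m/p-(m-1)/2}.
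\]
Let $1/p+1/p'=1$, so that $p'\leqslant2$. Integrating first in $x_d$, we get
\[
\|f\|_{p'}^{p'}\leqslant\sum_{i\geqslant0}\int_{\T^m}\Big(\sum_{2^i\leqslant\nu<2^{i+1}}\nu^{-1}j_\nu^{-2m/p}|P_{j_\nu}(x')|^2\Big)^{p'/2}dx'.
\]
Since $|P_j(x')|\lesssim j^m(1+j\operatorname{dist}(x',\Z^m))^{-d}$, each integral is $O(1)$, and $\|f\|_{p'}^{p'}\lesssim\log(2Y)$. By H\"older's inequality the upper limit in the statement is at least
\[
c\,\log^{-1/p'}(2Y)\sum_\nu\nu^{m/p-(m-1)/2},
\]
with $c>0$ independent of $Y$. The choice $Y=1$ proves (1). If $p\leqslant2+6/(d-4)=2m/(m-3)$, the exponent of $\nu$ is at least $-1$. The last expression is then at least $c\log^{1/p}(2Y)$, and (2) follows by letting $Y\to+\infty$.
\end{proof}

Since $p_d<4$ for $d\geqslant17$, we obtain in particular the counterpart in high dimension of the fourth power mean of \cite{Hu}.

\begin{corollary}
Let $d\geqslant17$, and let $\Omega\subset\R^d$ be a convex body with smooth boundary and positive Gaussian curvature. Then for $R>2$
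\[
\left\{\int_{\T^d}|\D(R\Omega-x)|^4dx\right\}^{1/4}\leqslant CR^{(3d-7)/4}.
\]
For some such body the reverse inequality holds, with a positive constant, along a sequence $R\to+\infty$.
\end{corollary}

\begin{thebibliography}{99}

\bibitem{BG} V. Bentkus, F. G\"otze, \emph{On the lattice point problem for ellipsoids}, Acta Arith. 80 (1997), 101--125.

\bibitem{B} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I}, Geom. Funct. Anal. 3 (1993), 107--156.

\bibitem{BCGT} L. Brandolini, L. Colzani, G. Gigante, G. Travaglini, \emph{$L^p$ and Weak-$L^p$ estimates for the number of integer points in translated domains}, Math. Proc. Cambridge Philos. Soc. 159 (2015), 471--480; arXiv:1503.06719.

\bibitem{CP} F. Chamizo, C. Pastor, \emph{Lattice points in elliptic paraboloids}, Publ. Mat. 63 (2019), 343--360.

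\bibitem{CGG} L. Colzani, B. Gariboldi, G. Gigante, \emph{$L^p$ norms of the lattice point discrepancy}, arXiv:1805.06520.

\bibitem{G} F. G\"otze, \emph{Lattice point problems and values of quadratic forms}, Invent. Math. 157 (2004), 195--226.

\bibitem{Gu} J. Guo, \emph{On lattice points in large convex bodies}, Acta Arith. 151 (2012), 83--108.

\bibitem{H} C. S. Herz, \emph{On the number of lattice points in a convex set}, Amer. J. Math. 84 (1962), 126--133.

\bibitem{Hl} E. Hlawka, \emph{\"Uber Integrale auf konvexen K\"orpern I}, Monatsh. Math. 54 (1950), 1--36.

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem{Hu} M. N. Huxley, \emph{A fourth power discrepancy mean}, Monatsh. Math. 173 (2014), 231--238.

\bibitem{K} D. G. Kendall, \emph{On the number of lattice points inside a random oval}, Quart. J. Math. Oxford 19 (1948), 1--26.

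\bibitem{M} W. M\"uller, \emph{Lattice points in large convex bodies}, Monatsh. Math. 128 (1999), 315--330.

\bibitem{Sc} S. Schlie, \emph{On the randomized lattice-point count problem}, arXiv:2611.16769.

\bibitem{So} C. D. Sogge, \emph{Fourier integrals in classical analysis}, Cambridge University Press, 1993.

\end{thebibliography}

\end{document}
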